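# The parametric h-principle for overtwisted contact structures on the 3-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which overtwisted contact structures on $S^3$ satisfy the parametric h-principle when no overtwisted disc is fixed. Index them by $k=d_3+\frac12$. For $k\le 0$ the h-principle holds in all degrees. For $k\ge1$ it holds below degree $k$ and fails in degree $k$, with infinite cyclic kernel. For $k=1$ the contact mapping class group is infinite dihedral, and there are infinitely many non-loose Legendrian unknots with the same classical invariants.

## 1. Introduction

Plane fields are cooriented, contact structures are positive, and contactomorphisms preserve coorientations. The components $\mathcal D_k$ of the space of plane fields on $S^3$ are indexed by $k=d_3+\frac12\in\mathbb Z$, so the standard structure has $k=0$. Each is weakly equivalent to $S^2\times\Omega^3_0S^3$. Let $\mathcal C_k\subset\mathcal D_k$ be the space of overtwisted contact structures, and choose $\xi_k\in\mathcal C_k$.

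**Previous results.** Eliashberg [E1] proved that $\mathcal C_k$ is nonempty and connected. He also proved a parametric h-principle for families with a *fixed* overtwisted disc; see [Dy, BEM, FFPS] for consequences and variants. Determining the homotopy type without a fixed disc is a long-standing problem, equivalent to Problem 31 of [EN].

Chekanov and Vogel [V] found that the h-principle fails on $\pi_1$ for exactly one overtwisted structure on $S^3$, our $\xi_1$ (called $\xi_{-1}$ in [V]). Fernández [F] proved the full h-principle for closed manifolds containing a surface that violates the Thurston–Bennequin bound on the Euler class. No rational homology sphere contains such a surface. The tight component on $S^3$ was determined by Eliashberg and Mishachev [EM]. To our knowledge, $\pi_j\mathcal C_k$ was not known for any $j\ge2$.

**Theorem A.**

1. If $k\le0$, the inclusion $\mathcal C_k\to\mathcal D_k$ is a weak homotopy equivalence.
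2. If $k\ge1$, the map $\pi_j\mathcal C_k\to\pi_j\mathcal D_k$ is split surjective for all $j$ and injective for $j<k$. For $j=k$ its kernel is isomorphic to $\mathbb Z$.

We do not compute the kernels for $j>k\ge1$.

**Theorem B.** The group $\pi_0\mathrm{Cont}(S^3,\xi_1)$ is the infinite dihedral group. For every $n\ge1$ and either sign, $(S^3,\xi_1)$ contains infinitely many Legendrian isotopy classes of oriented non-loose unknots with $(\mathrm{tb},\mathrm{rot})=(n,\pm(n-1))$.

Theorem B contradicts two statements of [V], which give the group $(\mathbb Z/2)^2$ and two isotopy classes. Our group has abelianization $(\mathbb Z/2)^2$, so the disagreement concerns only the upper bounds. Independently of our main argument, those two statements cannot both hold. By a theorem of Min, the group acts freely on the isotopy classes of oriented non-loose unknots with $\mathrm{tb}=1$ (see §7).

**Method.** Following Giroux [G2] and Vogel, we sweep out $S^3$ by spheres and study simultaneous retrograde connections. Our starting point is Huang's theorem [Hu] that Honda's bypass triangle changes the Hopf invariant by one. We deduce that an isolated overtwisted level with $n$ retrograde connections contributes between $1$ and $n-1$ to $k$. Structures with only finitely many overtwisted levels therefore form a "wall" of codimension $k$, and its complement satisfies the h-principle. We coorient the wall using the fact that two bypass triangles anticommute, and count intersections with it.

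## 2. Background

Let $S=S^2$. A *foliation* is a 1-form $\beta$ on $S$, up to a positive factor, with $d\beta\neq0$ at its zeros and with Euler number zero. These are the characteristic foliations of spheres in contact 3-spheres. Let $X$ be the directing vector field. A zero is positive or negative according to the sign of $\operatorname{div}X$. A foliation determines a contact germ along $S$. Let $\mathcal T$ be the open set of foliations whose germ is tight.

A *slab* is a contact manifold $S\times(\text{interval})$. The foliations of its *levels* $S\times\{t\}$ form its *movie*. On $S^3$ we use the levels of the standard height function.

An isolated positive zero is topologically a source, a saddle or a saddle-node. It has at most two incoming trajectories, each flanked by hyperbolic sectors. The same holds for negative zeros with time reversed. A *connection* is a trajectory between zeros. It is *retrograde* if it runs from a negative zero to a positive one. Let $G_\pm(\beta)$ be the graph formed by the zeros of sign $\pm$ and the connections between them.

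Call $\beta$ *acyclic* if its zeros have finite multiplicity and it has no closed leaf and no oriented cycle of connections. By Poincaré–Bendixson, every nonconstant trajectory is then a connection. Nearby foliations are also acyclic, and their trajectories shadow broken trajectories of $\beta$.

Near a flow box there are coordinates with $X=\partial_x$ and $\xi=\ker(dy-t\,dx)$, where $t$ increases upward. We call the direction of increasing $y$ *left*. Let $b\geq0$ be a bump function. Moving $S$ to the graph of $\varepsilon b$ replaces $X$ by $\partial_x+\varepsilon b\,\partial_y$. This is a *left push* if $\varepsilon>0$ and a *right push* if $\varepsilon<0$.

We use Gray stability, Giroux flexibility and the following known facts.

**(F1)** [G1, G2] Convex foliations are open and dense, and tightness is locally constant among them. An acyclic foliation without retrograde connections is convex. Its graphs $G_\pm$ have Euler characteristic $1$. It is tight if and only if $G_+$ is a tree, or equivalently $G_-$ is a tree.

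**(F2)** [Co] Gluing tight manifolds along a convex sphere preserves tightness. Hence a slab, or $S^3$, is tight if all its levels are.

**(F3)** [G2; V, §2] In a movie, a retrograde connection between nondegenerate saddles is crossed transversally, with the unstable separatrix moving from right to left. A slab is tight if all its levels are convex and tight except one, which has nondegenerate zeros and a single retrograde connection.

**(F4)** [E2] Suppose a closed transversal of a tight foliation bounds a disc $D$ out of which $X$ points. Then the sum $d_-(D)$ of the indices of the negative zeros in $D$ is at most $0$. This is the Bennequin inequality. Note that $d_-(S)=1$.

**(F5)** [E2, EM] A tight foliation bounds a tight ball, and the space of such fillings is weakly contractible. Two tight foliations cobound a tight slab, unique up to isotopy.

**(F6)** [E1; BEM, Theorem 1.6] Consider a family of plane fields on a ball, parametrized by a disc. Suppose it is contact near the boundary of the ball, over the boundary of the parameter disc, and near a continuously varying overtwisted disc. Then it is homotopic to a family of contact structures, relative to both boundaries.

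**The Hopf invariant of a path.** Sending $\beta$ to $(\beta,\operatorname{div}X)$ maps foliations into the space $\mathcal G$ of nowhere zero sections of $T^*S\oplus\mathbb R\cong S\times\mathbb R^3$ of degree zero. Lifting through the Hopf fibration gives $\mathcal G\simeq S^2\times\Omega^2S^3$, where the first factor consists of the constant maps.

By (F5), $\mathcal T$ is weakly equivalent to the space of all tight structures on the ball. That space shrinks to the sphere of planes at the centre. Thus $\mathcal T\to\mathcal G$ is equivalent to the inclusion of the first factor, and
$$H_1(\mathcal G,\mathcal T;\mathbb Z)=\mathbb Z,\qquad H_2(\mathcal G,\mathcal T;\mathbb Z/2)=H_2(\Omega^2S^3;\mathbb Z/2)=\mathbb Z/2. \tag{2.1}$$
The second group is generated by the Pontryagin square of the degree one class. Geometrically, this is the torus formed by two generating loops supported in disjoint discs of $S$.

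For a path $p$ with ends in $\mathcal T$, or a loop, let $\kappa(p)\in\mathbb Z$ be its class. The movie of a contact structure on $S^3$ has $\kappa=\pm(d_3+\frac12)$, with a universal sign that we fix below.

## 3. The Hopf invariant of one level

**Lemma 3.1.** Suppose the zeros of $\beta$ have finite multiplicity. Suppose all small left pushes and all small right pushes of $\beta$, in finitely many flow boxes, are limits of tight foliations. Then $\beta$ is acyclic.

*Proof.* Otherwise there is a closed leaf or an embedded cycle of connections $c$. Push left in one box on each edge of $c$.

Near each vertex, join the incoming edge to the outgoing edge by an arc crossing the leaves from left to right. At a saddle, slightly tilt a leaf in the hyperbolic sector between the two edges. At a saddle-node, pass through one hyperbolic sector and cross part of the parabolic sector. The arcs can reach the boxes arbitrarily close to $c$, so the pushes let us close them up. This gives a closed transversal along which $X$ points into the left disc $D$. By (F4), which passes to limits, $d_-(D)\ge1$.

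Right pushes similarly give a transversal whose left disc $D'$ has $d_-(D')\le0$. But $D$ and $D'$ contain the same zeros apart from saddle-nodes, which have index zero. ∎

Call an acyclic foliation *clean* if every broken trajectory from a negative zero to a positive zero is a single connection between nondegenerate saddles. Let $\gamma_1,\dots,\gamma_n$ be these connections. By shadowing, the only retrograde connections of nearby foliations are continuations of the $\gamma_i$. The resulting $n$ hypersurfaces cut a neighbourhood into convex *chambers*. We label a chamber by the set $I\subset[n]=\{1,\dots,n\}$ of connections that have been split to the left.

**Lemma 3.2.** A clean foliation is tight if it has tight chambers $\emptyset=I_0\subset\dots\subset I_n=[n]$ with $|I_j|=j$.

*Proof.* Perturb a thin slab so that its connections occur one at a time, in this order. It is then tight by (F2) and (F3), and the original germ embeds in it by Gray stability. ∎

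### A plug containing a bypass triangle

Fix $R$ large and $\eta>0$ small. Choose a function $g$, even in $x$, with these properties:

* $g=1-x^2+y^2$ on $[-R,R]^2$, $g=1$ outside a compact set, and $g(0,y)>0$.
* On the positive $x$-axis, $\partial_xg\ge-2x$, and $g$ has exactly two zeros. They are simple, with a single nondegenerate critical point between them.

Put $m=(2+\eta)x\chi$, where $\chi\ge0$ is a cutoff equal to $1$ on the support of $g-1$. The *plug* is the field $g\,\partial_x+my\,\partial_y$. We *insert* it into a rescaled flow box by first turning on $m$, and then interpolating linearly from $1$ to $g$.

Throughout the insertion the $x$-axis is invariant. All zeros lie on it and have the sign of $x$. Trajectories cross $x=0$ only in the positive direction, and $|y|$ is nonincreasing for $x<0$ and nondecreasing for $x>0$. At the end the axis carries, in order, a sink, a negative saddle, a positive saddle and a source. Pushes are always performed near the origin.

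On $\Delta=\{|z|\le R\}$, with $z=x+iy$, the plug is a small perturbation of $\overline{1-z^2}$. We call $\Delta$ a *hexagon*. Its boundary has six sides, in cyclic order
$$p,\ w',\ v,\ q,\ v',\ w.$$
The sides $p,v,v'$ are entrances and $q,w,w'$ are exits. The side $p$ is fed by the source, and $q$ drains into the sink. The sides $v,w'$ lie to the left of the axis.

Now vary the field inside $\Delta$ through
$$X_\theta=\overline{a^2-z^2},\qquad a=e^{\pm2\pi i(\theta-1/2)/3},\qquad \theta\in\mathbb R/3\mathbb Z .$$
Perturb this family slightly and $\mathbb Z/3$-equivariantly, so that the zero $a$ is positive, the zero $-a$ is negative, and $X_{1/2}$ is the plug. Cut off the dependence on $\theta$ near $\partial\Delta$.

The unperturbed field has first integral $\operatorname{Im}(a^2z-z^3/3)$. It follows that there is a retrograde connection exactly when $\theta\in\frac12+\mathbb Z$. Choose the sign in $a$ so that increasing $\theta$ splits it to the left. At the integer values, called *states*, the stable separatrices of the positive saddle and the unstable separatrices of the negative saddle join these sides:

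| state | positive saddle | negative saddle |
|---|---|---|
| $0$ | $p,v$ | $q,w$ |
| $1$ | $p,v'$ | $q,w'$ |
| $2\equiv-1$ | $v,v'$ | $w,w'$ |

The loop $\theta\mapsto X_\theta$ is the bypass triangle. Its two zeros make one full turn about each other, so the preimages of the two poles link once. Its Hopf invariant is therefore $\pm1$, as in [Hu]. **We normalize $\kappa$ so that this loop has $\kappa=1$.**

A *diagram* is an acyclic foliation with disjoint hexagons $\Delta_1,\dots,\Delta_n$ such that:

* every retrograde connection lies in a hexagon;
* trajectories leaving a hexagon end at negative zeros, and trajectories entering one come from positive zeros, in both cases without meeting a hexagon again.

We refer to the indices $1,\dots,n$ as *gates*. Varying the hexagons independently gives foliations $\beta(\theta)$ for $\theta\in\mathbb R^n$. They are all clean, and they are convex at lattice points. By Lemma 3.2, **a face of the lattice whose vertices are all tight lies in $\mathcal T$.**

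**Lemma 3.3.** Let $\beta$ be acyclic, with retrograde connections $\gamma_1,\dots,\gamma_n$. Insert a plug in a suitably thin box along each $\gamma_i$.

(a) Throughout the insertion, small simultaneous left pushes are convex, and so are small simultaneous right pushes.

(b) The result of the insertion is a diagram.

(c) If no broken trajectory contains two of the $\gamma_i$, any thin boxes will do and they can be treated independently. A push in either direction then removes $\gamma_i$ and creates no new retrograde connection.

*Proof.* By shadowing, a broken trajectory that leaves a thin box never returns to it. So all the foliations considered are acyclic.

Consider a trajectory leaving a box on the left of $\gamma_i$. It shadows a broken trajectory of $\beta$ on the left. At a positive zero it crosses a hyperbolic sector and leaves on the left of an outgoing separatrix. At a negative zero it does the same or is absorbed. In another box, unpushed or pushed left, it stays on the left or is absorbed by a negative zero. By acyclicity it ends at a negative zero. The same argument applies on the right, and in reversed time. With (F1) this proves (a) and (c).

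For (b), order the $\gamma_i$ compatibly with the flow and make each box much thinner than its predecessors. Trajectories through the sides $w,w'$ of $\Delta_i$ leave their box at a definite distance from $\gamma_i$. They therefore miss all later boxes. ∎

### Cubes

Consider a diagram for which $\beta(0,\dots,0)$ and $\beta(1,\dots,1)$ are tight. We call the family over $[0,1]^n$ a *cube* and identify its vertices with subsets of $[n]$. Let $k$ be the value of $\kappa$ on its diagonal. The cube is *extremal* if $k=n-1$. A vertex is *intermediate* if it is neither $\emptyset$ nor $[n]$.

The positive zeros outside the hexagons, with their connections, form a forest with $n+1$ components. In state $s$, gate $i$ adds an edge to this forest. Let $e_i^s$ be the boundary of that edge in the reduced $H_0$ of the forest with $\mathbb Z/2$ coefficients. By (F1), a lattice point $(s_i)$ is tight exactly when the $e_i^{s_i}$ form a basis. Thus if $M$ expresses the $e_i^1$ in the basis $e_i^0$, a vertex $I$ is tight exactly when the principal minor $\det M_I$ is nonzero.

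Since $e_i^0+e_i^1+e_i^2=0$, *either none or exactly two of the three states of a gate are tight*, when the other gates are fixed. This is a form of the bypass relation of [HKM].

Call a gate $c$ *essential* if neither $\{c\}$ nor $[n]\setminus\{c\}$ is tight. Then both ends of the cube remain tight when $c$ is put in state $2$. Freezing $c$ in that state gives a cube with $n-1$ gates and some invariant $k'$. We claim that
$$k=k'+1. \tag{3.1}$$
Indeed, move $\theta_c$ from $0$ to $-1$ along a tight edge, then around the triangle to $2$. Cross the smaller cube, and return $\theta_c$ from $2$ to $1$ along a tight edge. This path is homotopic to the diagonal.

**Lemma 3.4.** A cube with $n\geq1$ gates has $0\le k\le n-1$. If $k=0$, its centre is tight. If it is extremal, no intermediate vertex is tight, and freezing any proper subset of the gates in state $2$ leaves an extremal cube.

*Proof.* If $n=1$, the edge is tight and $k=0$. If $n\ge2$ and a gate is inessential, remove it by crossing its tight edge first or last. This does not change $k$. If it is essential, apply (3.1). Induction gives the inequality. When $k=0$ it also gives a chain of tight vertices, so Lemma 3.2 applies.

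A tight intermediate vertex splits the cube into two cubes, which forces $k\le n-2$. So in an extremal cube with $n\geq2$ every gate is essential, and (3.1) gives the last claim. ∎

### The main inequality

Call an acyclic foliation $\beta$ *admissible* if its simultaneous right and left pushes $\beta_-,\beta_+$ along the retrograde connections are tight. Let $p(\beta)$ be the short path from $\beta_-$ to $\beta_+$, and put $k(\beta)=\kappa(p(\beta))$.

Suppose a level has zeros of finite multiplicity and all other nearby levels are tight. It is admissible by Lemmas 3.1 and 3.3. Its pushes are joined to the nearby levels through tight spheres, so $k(\beta)$ is the invariant of the movie of a thin slab around it.

**Lemma 3.5.** Let $\beta^s$ be a path of foliations with flow boxes, such that all small pushes $\beta^s_\pm$ are convex and tight. Then tightness of $\beta^s$ is independent of $s$. If $\beta^0$ is induced on a sphere, the path is induced by an isotopy of that sphere within any given neighbourhood, and both open sides of the sphere are tight in a small such neighbourhood.

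*Proof.* Realize the path by germs. Move the two pushed spheres slightly apart by contact vector fields, so that they bound a slab. Its boundary is convex for all $s$ and all small push sizes. By Gray stability and Giroux flexibility, these slabs, completed by invariant collars, are contactomorphic continuously in all parameters.

The slabs shrink to the sphere as the sizes tend to zero, and a completion embeds in any neighbourhood of its slab. This gives the claims about tightness of $\beta^s$ and about the isotopy. Finally, each open side of the sphere in the completion is an increasing union of tight invariant collars. ∎

**Proposition 3.6.** An admissible foliation with $n$ retrograde connections satisfies
$$0\le k(\beta)\le\max(n-1,0).$$
It is tight if and only if $k(\beta)=0$.

*Proof.* By Lemmas 3.3 and 3.5, inserting plugs changes neither $k(\beta)$ nor tightness. Lemma 3.4 then gives the inequality and shows that $k(\beta)=0$ implies tightness. Conversely, if $\beta$ is tight then $p(\beta)\subset\mathcal T$. ∎

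**Corollary 3.7.** If all convex foliations near $\beta$ are tight, then $\beta$ is tight.

*Proof.* Perturb a thin slab so that every level has zeros of finite multiplicity and at most one retrograde connection. Each level is admissible by Lemma 3.1, hence tight by Proposition 3.6. Apply (F2) and Gray stability. ∎

We can now check our sign convention. By [EF], the structure with $d_3=\frac12$ contains a non-loose unknot. A generic sphere through this knot has tight complement, so $\kappa\ge1$ by Proposition 3.6. Hence $\kappa=d_3+\frac12$.

### Extremal foliations

Call an admissible foliation *extremal* if $n\ge2$ and $k(\beta)=n-1$.

**Lemma 3.8.** The connections of an extremal foliation can be indexed by $\mathbb Z/n$ so that the following hold.

(a) All $\gamma_i$ start in one component $N$ of $G_-$ and end in one component $P$ of $G_+$. The graph $G_-$ is a forest with components $N,W_1,\dots,W_n$. The separatrix $\gamma_i$ ends in $W_i$ after a right push and in $W_{i+1}$ after a left push.

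(b) No trajectory runs from $P$ to $N$. In particular, no broken trajectory contains two of the $\gamma_i$.

(c) Extremal diagrams with $n$ gates exist, and any two are joined by a path of such diagrams. For $n=2$ there is one that is invariant under a half-turn exchanging the gates.

*Proof.* Insert plugs. Regard $M$ as the adjacency matrix of a directed graph. It has a directed cycle, and a shortest one gives a nonzero principal minor. By Lemma 3.4 this cycle has length $n$. So $M$ is a cyclic permutation matrix, and we may assume $e_i^0=e_{i+1}^1$.

The components feeding the sides $p_i$ and $p_{i+1}$ are then both endpoints of the $i$-th edge of the tree in state $(0,\dots,0)$. They form a closed walk that uses each edge at most once, so the walk is constant. Thus a single component $P$ feeds all the $p_i$. Each other component $Q_i$ feeds exactly $v_i$ and $v'_{i+1}$.

Remove small disc neighbourhoods, with transverse boundary, of the positive and negative trees outside the hexagons. What remains consists of the trajectories through the hexagons, together with product strips joining corners of hexagons. The hexagons and the $Q_i$ form an annular necklace, with all the $p_i$ on one side and all the $q_i$ on the other. The strips not adjacent to a $Q_i$ run along $P$, so they join consecutive hexagons.

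This determines the whole pattern. One negative disc $N$ meets the sides $q_i$. Each of the others meets two sides $w'_{i-1},w_i$. No strip joins $P$ to $N$. This proves (a). It also proves (b), since the boxes could be chosen to miss any given trajectory from $P$ to $N$.

Placing a single source or sink in each disc realizes the pattern, symmetrically if desired. Given two realizations, an isotopy of $S$ matches them outside the discs. On each disc both are defined by forms with $d\beta$ of one sign, which can be rescaled to agree near the boundary. Linear interpolation, perturbed to keep multiplicities finite, proves (c). ∎

## 4. Generic families and flexibility

Call a connection *rigid* if it starts at a negative zero or a nondegenerate saddle, and ends at a positive zero or a nondegenerate saddle. Put
$$\operatorname{cod}\beta=\#\{\text{rigid connections}\}+\sum_{\text{zeros}}(\text{multiplicity}-1).$$

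**Lemma 4.1.** In a generic finite-dimensional family $\xi_z$ with movies $\beta_{z,t}$, the set
$$\Big\{z:\ \sum_t\max(\operatorname{cod}\beta_{z,t}-1,\,0)\ge j\Big\}$$
lies in a countable union of submanifolds of codimension $j$. The equations for the persistence of saddle connections are transverse.

*Proof.* Every zero has a nonzero eigenvalue. Hence having multiplicity at least $r+1$ is a condition of codimension $r$.

Each end of a rigid connection lies on a local stable, unstable or centre curve. These curves can be chosen to depend on the vector field with any prescribed finite smoothness, and countably many local choices suffice. A rigid connection therefore satisfies one equation from a countable list: two such curves, flowed for a bounded time, meet a transversal at the same point.

The contact condition is open, so we may perturb independently near distinct zeros and in boxes on distinct connections. Thus any finite set of these equations is independent. Each level involved contributes one free variable $t$. Parametric transversality finishes the proof. ∎

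Let $\mathcal U_k\subset\mathcal C_k$ consist of the structures with more than $\max(k,0)$ overtwisted levels. By (F2), having at least $r$ overtwisted levels is equivalent to having $r$ disjoint overtwisted slabs. So $\mathcal U_k$ is open, and $\mathcal U_k=\mathcal C_k$ for $k\le0$.

Suppose a member of a generic $d$-parameter family in $\mathcal C_k$ has only finitely many overtwisted levels $\beta_t$. Let $n_t$ be their numbers of retrograde connections. Proposition 3.6 and Lemma 4.1 give
$$k=\sum_tk(\beta_t),\qquad 1\le k(\beta_t)\le n_t-1\le\operatorname{cod}\beta_t-1,\qquad \sum_t(\operatorname{cod}\beta_t-1)\le d. \tag{4.1}$$
This member therefore lies outside $\mathcal U_k$, and $1\le k\le d$. In particular, every member of a generic family in $\mathcal U_k$ has infinitely many overtwisted levels.

**Proposition 4.2.** The inclusion $\mathcal U_k\to\mathcal D_k$ is a weak homotopy equivalence.

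*Proof.* Take a map $(D^{d+1},S^d)\to(\mathcal D_k,\mathcal U_k)$ that is generic on $S^d$. We deform it into $\mathcal U_k$. Put $r=\max(k,0)+1$.

*Choosing slabs.* Triangulate $S^d$ finely. To each simplex $\sigma$ assign a finite list of closed slabs, each containing a continuous family of overtwisted discs over $\sigma$. We can arrange that each list contains $r+d+1$ disjoint slabs, and that the list of a face contains the list of every simplex containing it.

Let $h_j(\sigma)$ be the lowest possible top of $j$ disjoint slabs from the list of $\sigma$. Let $J(\sigma)$ be the highest slab in a system realizing $h_{\dim\sigma+1}(\sigma)$. If $\sigma$ is a proper face of $\tau$, the bottom of $J(\tau)$ is above
$$h_{\dim\tau}(\tau)\ge h_{\dim\sigma+1}(\sigma).$$
So $J(\tau)$ lies above $J(\sigma)$. Moreover, $r$ disjoint slabs from the list of $\sigma$ lie above $J(\sigma)$.

*Creating a fixed disc.* After rotations preserving the levels and a deformation near the south pole, all members of the family agree with a fixed Darboux model on a polar ball $O$ below all these slabs. Fix a homotopy of plane fields, supported in $O$, from this model to a contact structure $\eta$. Choose $\eta$ to have an interval of overtwisted levels and an overtwisted disc above them. Apply the homotopy over a collar $S^d\times[0,1]$, and use $\eta$ on $O$ over the rest of $D^{d+1}$.

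*Making the family contact.* Treat the cells $\sigma\times[0,1]$ in order of dimension. On each, apply (F6) to the ball below the top of $J(\sigma)$, using the disc in $J(\sigma)$. Earlier steps have not changed that disc, and the $r$ slabs above it are untouched. Over the rest of $D^{d+1}$, apply (F6) using the disc of $\eta$, keeping its interval of overtwisted levels fixed. The resulting family lies in $\mathcal U_k$. ∎

This proves Theorem A(1). For $k\ge1$ it gives split surjectivity in all degrees. By (4.1), generic families of dimension less than $k$ lie in $\mathcal U_k$, which gives injectivity for $j<k$. It remains to compute
$$K_k=\ker(\pi_k\mathcal C_k\to\pi_k\mathcal D_k).$$

## 5. Signs

Fix a loop $\zeta$ in $\mathcal G$ with $\kappa(\zeta)=1$. Let $p$ be a path with ends in $\mathcal T$. A *filling* of $p$ is a mod 2 two-chain in $\mathcal G$ with boundary $p+\kappa(p)\zeta$ modulo chains in $\mathcal T$, taken up to relative homology. By (2.1) the set $\Lambda(p)$ of fillings has two elements, written $\pm\lambda$.

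Homotopies of paths with ends in $\mathcal T$ transport fillings. Adding chains gives a product $\Lambda(p)\times\Lambda(q)\to\Lambda(pq)$. A path in $\mathcal T$ has the canonical filling $1$, given by the zero chain.

Applied to movies, $\Lambda$ is a double cover of $\mathcal C_k$. **It is trivial along any loop that is null-homotopic in $\mathcal D_k$.** Indeed, the null-homotopy can be made contact near both poles, and it then gives a family of paths with ends in $\mathcal T$.

**Lemma 5.1.** For each tight foliation with a hexagon in state $2$, one can choose a filling $\delta$ of the triangle loop with the following property. Transport along any path $\ell$ between two such foliations, carrying a hexagon in state $2$, takes $\delta$ to $(-1)^{\kappa(\ell)}\delta$.

*Proof.* Consider pairs consisting of an embedding of $\Delta$ and a section in $\mathcal G$ that equals the state $2$ model on its image. This space fibres over the space of embeddings, which is equivalent to $SO(3)$. The fibre is a component of $\Omega^2S^2$. It suffices to show that the torus swept out by the triangle along a loop $\ell$ of pairs has class $\kappa(\ell)\bmod2$.

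For loops in the fibre, this is the description of the generator in (2.1). The remaining generator is a full rotation of $S$, which has $\kappa=0$. Sweeping by this rotation defines a homomorphism $H_1(\mathcal G,\mathcal T)\to H_2(\mathcal G,\mathcal T;\mathbb Z/2)$. The source is generated by the diagonal of the symmetric cube in Lemma 3.8(c). That path is invariant under a half-turn, so its full sweep is twice a relative cycle. Hence the homomorphism vanishes. ∎

Thus $\delta$ slides freely along tight paths, while triangles in different hexagons satisfy
$$\delta_c\delta_{c'}=-\delta_{c'}\delta_c .$$

Take an extremal cube and order its gates as $c_1,\dots,c_k,e$. Call the $c_i$ the *columns* and $e$ the *free gate*. Consider the following path:

1. Move all columns from $0$ to $-1$.
2. Run the triangles of $c_1,\dots,c_k$, in this order.
3. Move the free gate from $0$ to $1$.
4. Move all columns from $2$ to $1$.

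By Lemma 3.4, steps 1, 3 and 4 lie in tight faces. The path is homotopic to the diagonal in $\mathbb R^n$. So we obtain a filling of the diagonal,
$$\lambda(c_1,\dots,c_k;e)=1\cdot\delta_{c_1}\cdots\delta_{c_k}\cdot1\cdot1. \tag{5.1}$$

**Lemma 5.2.** The filling (5.1) is alternating in all $n$ gates.

*Proof.* It is alternating in the columns by anticommutativity. For a cube with two gates, write $\lambda(c;e)=\epsilon\lambda(e;c)$. By Lemma 3.8(c), the sign $\epsilon$ is the same for all such cubes. Freezing the earlier columns shows that exchanging the last column and the free gate always multiplies $\lambda$ by $\epsilon$.

In an extremal cube with three gates, apply the two adjacent transpositions alternately, three times each. This returns the original order, so $(-\epsilon)^3=1$. Hence $\epsilon=-1$. ∎

The form $\bigwedge_i d(t_{c_i}-t_e)$ on $\mathbb R^n/\mathbb R(1,\dots,1)$ is also alternating in the gates. So (5.1) assigns a filling $\lambda(o)$ to each orientation $o$ of $\mathbb R^n/\mathbb R$, with $\lambda(-o)=-\lambda(o)$. For $n=1$ an orientation is a sign, and we set $\lambda(\pm)=\pm1$.

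Next consider a cube with $k=n-2$. A tight intermediate vertex $I$, with complement $J$, splits it into two extremal cubes. It also determines the ray
$$\{t_i=0\ (i\in I),\quad t_j=s\ (j\in J)\ :\ s>0\}\subset\mathbb R^n/\mathbb R,$$
whose normal space is $\mathbb R^I/\mathbb R\oplus\mathbb R^J/\mathbb R$. Fix an orientation of $\mathbb R^n/\mathbb R$. Choose $o_I,o_J$ so that $o_I\wedge o_J\wedge ds$ is positive, and put $\mu_I=\lambda(o_I)\lambda(o_J)$. This is a filling of the diagonal.

**Lemma 5.3.** A cube with $k=n-2$ has either no tight intermediate vertex or exactly two. In the second case their fillings $\mu_I$ are opposite.

*Proof.* We induct on $n$. If $n=2$, the whole cube is tight and the two rays are opposite, so the claim holds. Let $n\ge3$.

*There is an essential gate.* Two tight intermediate vertices cannot be nested, since that would give $k\le n-3$. Suppose no gate is essential. If one singleton $\{e\}$ is tight, then no $[n]\setminus\{c\}$ with $c\ne e$ is tight. So all singletons are tight, and no pair is. The principal minors of sizes one and two then force every entry of $M$ to equal $1$, contradicting invertibility. If no singleton is tight, then all complements of singletons are, and the same argument applies to $M^{-1}$.

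*Freezing an essential gate $c$ in state $2$ preserves the tight intermediate vertices.* By (3.1), the induction hypothesis applies to the frozen cube. If $I$ is a tight intermediate vertex, the part $I$ or $J$ containing $c$ has at least two elements. By Lemma 3.4, $I\setminus\{c\}$ is then a tight intermediate vertex of the frozen cube. Conversely, each such vertex comes from exactly one $I$, because exactly two states of $c$ are tight.

*Signs.* Use $c$ as the first column of the part containing it. The other part is an extremal cube both with $c$ in its original state and with $c$ in state $2$, since the two versions are joined at both ends by tight edges. All vertices used in its formula (5.1) are therefore tight in both versions. So its filling can be transported from one version to the other.

If $c\in I$, this gives
$$\mu_I=1\cdot\delta_c\cdot\mu'_{I\setminus\{c\}}\cdot1,$$
where $\mu'$ refers to the frozen cube, oriented by deleting an initial factor $dt_c$. If $c\in J$, moving $\delta_c$ past the first part contributes $(-1)^{|I|-1}$ by Lemma 5.1. Moving $dt_c$ past $o_I$ contributes the same sign. So the same formula holds, and induction completes the proof. ∎

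For an extremal foliation $\beta$, define $\lambda(\beta,o)\in\Lambda(p(\beta))$ by inserting plugs and transporting (5.1) back. If $\beta$ is clean, the space of thin boxes is connected, so the result is independent of the boxes. It varies continuously with $\beta$ while the connections persist. If $\beta$ is not clean, we fix one choice of boxes.

**The free gate need not be plugged** when computing $\lambda(\beta,o)$. While its plug is inserted, steps 1 and 4 remain tight by Lemmas 3.2, 3.3(c) and 3.8(b). Step 3 remains tight by Lemma 3.5.

## 6. The wall-crossing invariant

Let $k\ge1$. For a generic family $\xi_z$, let $Z=\{z:\xi_z\notin\mathcal U_k\}$. Call $z\in Z$ *regular* if all its overtwisted levels are clean and extremal.

Near such a level, let $\tau_i(z)$ be the height at which the connection $\gamma_i$ occurs. A level of height $t$ different from all the $\tau_i$ lies in the chamber $\{i:\tau_i<t\}$. By Lemma 3.4, $Z$ is locally given by the equations $\tau_1=\dots=\tau_n$, one set for each overtwisted level. It is therefore a submanifold of codimension $k$, with normal space
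$$\mathbb R^{n_1}/\mathbb R\oplus\dots\oplus\mathbb R^{n_m}/\mathbb R,$$
where the levels are ordered by height. To a coorientation $o_1\wedge\dots\wedge o_m$ assign the filling $\prod_j\lambda(\beta_j,o_j)$ of the whole movie. This identifies coorientations with fillings. **A trivialization of $\Lambda$ over the family therefore coorients the regular part of $Z$.**

By (4.1), in a generic $k$-parameter family all points of $Z$ are regular and isolated. For a based sphere representing an element of $K_k$, trivialize $\Lambda$ using a fixed filling at the base point, which we take in $\mathcal U_k$. Let $\nu$ be the signed count of the points of $Z$.

**Proposition 6.1.** The count $\nu$ defines a homomorphism $K_k\to\mathbb Z$.

*Proof.* Additivity is clear, so we must prove homotopy invariance. Take a generic homotopy. It has $k+1$ parameters, and the trivialization of $\Lambda$ extends over it.

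The nonregular points of $Z$ form a compact set, which is countable by Lemma 4.1. We show that each has a neighbourhood with the following property: the boundary of any compact domain in it, if it avoids nonregular points and is transverse to $Z$, meets $Z$ algebraically zero times. This suffices. We can cover the nonregular points by finitely many disjoint such domains, and outside them $Z$ is a compact oriented 1-manifold.

By (4.1), at a nonregular point all overtwisted levels but one are clean and extremal. Those levels only contribute extra normal coordinates, which we suppress. The remaining level $\beta$, with $n$ retrograde connections, is of one of two types:

* (I) $k(\beta)=n-2$ and $\operatorname{cod}\beta=n$;
* (II) $\beta$ is extremal and not clean, and $\operatorname{cod}\beta=n+1$.

In type (I), $\beta$ is clean and the $\tau_i$ give coordinates in $\mathbb R^n/\mathbb R$. The set $Z$ consists of the origin and the rays of the tight intermediate vertices. By Lemma 3.3(c), the fillings on these rays can be computed in the plugged cube. Lemma 5.3 says that there are no rays, or one incoming and one outgoing ray. This proves the claim for type (I).

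For type (II), we express $Z$ locally as the zero set of a continuous map $\Phi$ to $\mathbb R^{n-1}$. We then show that $\Phi$ induces the given coorientation at regular points, up to one overall sign. This proves the claim, since a map from a closed oriented manifold to a vector space of the same dimension has algebraically no zeros.

**The geometry of type (II).** By Lemma 3.8(b), the single extra degeneracy occurs at an end of some retrograde connection. We treat the positive end $y$ of $\gamma_0$. The other case is identical with time reversed and $G_+$ in place of $G_-$. Either $y$ is a degenerate zero, or it is a saddle connected to another positive saddle $y'$.

The forest $N\cup W_1\cup\dots\cup W_n$ persists under perturbation. Let $b_i$ be the unstable separatrix continuing $\gamma_i$. A nearby foliation in which no $b_i$ is retrograde is convex. It is tight exactly when the $b_i$ end in distinct trees $W_j$.

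Choose a thin disc around $P$. Its boundary consists of short entrance arcs $T_i$ transverse to the $\gamma_i$, alternating with exit arcs. By Lemma 3.8, the exit between $T_{j-1}$ and $T_j$ drains into $W_j$. Trajectories in the disc do not cross. So for every nearby foliation:

> $(*)$ As a point moves from right to left along $T_i$, its destination runs monotonically through $W_i,W_{i-1},\dots,W_{i+1}$, possibly skipping some of the intermediate trees.

**Case 1: only $\gamma_0$ ends at $y$.** For $i\ne0$, the end of $\gamma_i$ is a nondegenerate saddle whose unstable separatrices go to sinks. So the height $\tau_i$ is defined, and $b_i$ ends in $W_i$ for $t<\tau_i$ and in $W_{i+1}$ for $t>\tau_i$. Call a gate with this last property *passive*.

Write $W_{f(t)}$, with $1\le f(t)\le n$, for the destination of $b_0$ when it is not retrograde. The function $f$ is locally constant in $(z,t)$. It equals $n$ at the bottom of the slab and $1$ at the top. By Lemma 4.1 and (F3), it is defined on a dense set of heights for each $z$.

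For a dense set of $z$, all levels have $\operatorname{cod}\le1$. For those $z$, (F3) and $(*)$ show that $f$ is nonincreasing. By local constancy it is nonincreasing for every $z$. Hence the height $\tau_i'(z)$ at which $f$ drops to a value at most $i$ is continuous in $z$.

A convex level is tight exactly when $b_i$ ends in $W_i$ for $1\le i<f$ and in $W_{i+1}$ for $f\le i<n$. If some $\tau_i\ne\tau_i'$, there is thus an interval of overtwisted levels. If all $\tau_i=\tau_i'$, only the finitely many levels with $\operatorname{cod}\ge2$ can be overtwisted. So $Z$ is the zero set of
$$\Phi=(\tau_1-\tau_1',\dots,\tau_{n-1}-\tau_{n-1}').$$
At a regular point the $\tau'_i$ are heights of saddle connections, so $\Phi$ is a submersion there.

**The sign in Case 1.** We claim that at every regular point, the filling assigned to the coorientation $\bigwedge_i d\Phi_i$ is the filling of $\beta$ with columns $1,\dots,n-1$ and free gate $0$. To compare them, extend the movie through tight foliations so that it runs from $\beta_-$ to $\beta_+$.

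Each level is obtained from a foliation $\bar\beta_t$, with connections at gates $1,\dots,n-1$, by pushes having the signs of $t-\tau_i$. Enlarge these pushes and insert plugs in $\bar\beta_t$ at those gates. This moves each $b_i$, $i\neq0$, further to the side on which it already lies. By passivity and $(*)$ its destination does not change. The separatrix $b_0$ is unaffected. By Corollary 3.7, tight levels stay tight. On the overtwisted levels, this is the deformation used to define their fillings.

We obtain a family $\bar\beta_t(\theta)$. The movie becomes a path along which $\theta_i$ passes from $0$ to $1$ at height $\tau_i$. Let $\mathcal R$ be the set of $(t,\theta)$, with $\theta$ taken modulo $3$, such that for every $i$
$$\theta_i\in[-1,0]\ \text{ if } t<\tau_i,\qquad \theta_i=2\ \text{ if } t=\tau_i,\qquad \theta_i\in[1,2]\ \text{ if } t>\tau_i .$$
In any convex foliation near $\mathcal R$, the separatrix $b_0$ joins $N$ to $W_f$. A gate $i<f$ joins $W_i$ to $N$ or to $W_{i+1}$. A gate $i\ge f$ joins $W_{i+1}$ to $N$ or to $W_i$. Thus $G_-$ is a tree, and $\mathcal R$ maps into $\mathcal T$ by Corollary 3.7.

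At each overtwisted level, take the connection formed by $b_0$ as the free gate. The product of the fillings is then represented by a path in $\mathcal R$, interrupted by the triangles $\delta_i$ in the order of the heights $\tau_i$. The set $\mathcal R$ deformation retracts onto the line $\theta=(2,\dots,2)$, keeping fixed each coordinate that already equals $2$. By Lemma 5.1 we can slide all the $\delta_i$ to the bottom of this line without changing their order.

The result is formula (5.1) for $\beta$, with its columns in that order. The coorientation used is the wedge of the $d\Phi_i$ in the same order. Lemma 5.2 now proves the claim. This argument used only that gates $1,\dots,n-1$ are passive along the given movie.

**Case 2: two connections end at $y$.** Then $y$ is a nondegenerate saddle. One unstable separatrix goes to $y'$ and the other goes to a sink. We may label the two connections $\gamma_0,\gamma_1$ so that this sink lies in $W_1$. All other gates are passive.

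The tree $W_1$ receives $b_0$ exactly when $t>\tau_0$, and $b_1$ exactly when $t<\tau_1$. It receives no other $b_i$. Hence $Z$ lies in the hypersurface $\tau_0=\tau_1$.

On this hypersurface let $W_{f(t)}$ be the destination of $b_0$ for $t<\tau_0$, and of $b_1$ for $t>\tau_0$. These trajectories pass $y$ and then $y'$, so $f$ takes only its initial value $n$ and its final value $2$. If the level $\tau_0$ is clean, $f$ does not jump there, because both trajectories follow the same unstable separatrix of $y$. The argument of Case 1 then shows that $f$ is nonincreasing.

If $n\ge3$, the function $f$ drops at a height $\tau'$ that depends continuously on $z$. Extend $\tau'$ off the hypersurface by a smooth projection. Then $Z$ is the zero set of
$$\Phi=(\tau_1-\tau_0,\ \tau_2-\tau',\ \dots,\ \tau_{n-1}-\tau').$$

At a regular point $\tau'\ne\tau_0$. If $n=2$ or $\tau'<\tau_0$, all gates except $0$ are passive. The sign computation above assigns the filling $\lambda(1,2,\dots,n-1;0)$ of $\beta$ to the coorientation given by $\Phi$. If $\tau'>\tau_0$, all gates except $1$ are passive. The same computation gives $-\lambda(0,2,\dots,n-1;1)$, where the sign comes from the first component of $\Phi$. These two fillings agree by Lemma 5.2. ∎

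## 7. Generators

A *slice* is a small $k$-disc transverse to the wall at a regular point, regarded as a map $(D^k,\partial D^k)\to(\mathcal C_k,\mathcal U_k)$. Slices exist. Take the germs of $k$ extremal diagrams with two gates, join them by tight slabs, and cap with tight balls.

By Proposition 4.2, the boundary of a slice bounds a disc in $\mathcal U_k$ that is homotopic to the slice in $\mathcal D_k$, relative to the boundary. Their union gives an element
$$u\in K_k\quad\text{with}\quad\nu(u)=\pm1 .$$

**Lemma 7.1.** Up to orientation, any two slices are homotopic as maps of pairs.

*Proof.* By (F5), the class of a slice depends only on the ordered list of foliations of its overtwisted levels.

Any two clean extremal foliations with $n$ gates are joined by a path that inserts plugs, deforms the diagram using Lemma 3.8(c), and removes plugs. Lemma 3.5 realizes this path by an isotopy of the level. Along it, vary the contact structure by pushes of sizes $\varepsilon_i$ with $\sum\varepsilon_i=0$. At both ends of the path these variations give the corresponding factor of a slice.

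For $\varepsilon\neq0$ some gate is pushed left and another right. By Lemma 3.8(a), every nearby convex foliation then has disconnected $G_-$, so there is an interval of overtwisted levels. We therefore have a homotopy of pairs. The class of a slice thus depends only on the list $(n_1,\dots,n_m)$.

It remains to split a level with $n\ge3$. Choose $P$ to be a star, with a central source joined to the saddles $y_i$ at the ends of the $\gamma_i$. Slide the edge of $y_1$ across $y_0$. At the moment $s=0$ of the slide there is a connection from $y_0$ to $y_1$, as in Case 1 of §6.

Pushes at gates $i\ge1$ vary the $\tau_i$ and do not change the $\tau_i'$. So for each small $s$, the resulting disc meets the wall in exactly one point. Before the slide, $f$ jumps from $n$ to $1$. After it, $f$ jumps from $n$ to $2$ and then from $2$ to $1$. This replaces $n$ by $(n-1,2)$. Repeating reduces every list to $(2,\dots,2)$. ∎

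Take the slice whose levels all carry the symmetric diagram of Lemma 3.8(c). Rotate one level by a half-turn and restore the tight pieces by (F5). This exchanges the two gates of that level. It therefore gives **a free homotopy from the slice to itself with the opposite orientation.**

**End of the proof of Theorem A for $k\ge2$.** By Proposition 4.2, $K_k\cong\pi_k(\mathcal C_k,\mathcal U_k)$ and $\pi_1\mathcal U_k\cong\mathbb Z/2$. A generic representative meets the wall in finitely many regular points. By Lemma 7.1, $K_k$ is therefore generated by the $\mathbb Z/2$-orbit of $u$.

The half-turn shows that $-u$ lies in this orbit, and $-u\neq u$ because $\nu(u)=\pm1$. So the orbit is $\{u,-u\}$. Thus $K_k$ is cyclic, and $\nu$ is an isomorphism. ∎

**The case $k=1$.** Fix a germ that is invariant under the half-turn and induces the symmetric diagram. Consider the contact structures that agree with a rotated copy of this germ near the equator and have tight caps. By (F5) they form a space weakly equivalent to $SO(3)/(\mathbb Z/2)$. Let $s$ be the half-turn loop in this space. Then $s^2$ is the full rotation loop $\rho$.

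Since $s$ reverses the slice, it is homotopic to a loop that crosses the wall exactly once. By Lemma 7.1, $\pi_1\mathcal C_1$ is generated by $s$ and the generator $\psi$ of $\pi_1\mathcal U_1\cong\mathbb Z/2$.

The class $\rho$ is also represented by rotating a base point in $\mathcal U_1$, so it lies in $\pi_1\mathcal U_1$. Being a square, it maps trivially to $\pi_1\mathcal D_1=\mathbb Z/2$. Hence $\rho=1$ by Proposition 4.2.

So $\pi_1\mathcal C_1$ is generated by two involutions. It is infinite because $\nu$ is onto, and hence it is infinite dihedral. Its index two subgroup $K_1$ surjects onto $\mathbb Z$, so $K_1$ is the translation subgroup and $K_1\cong\mathbb Z$. This completes the proof of Theorem A. ∎

**Proof of Theorem B.** Gray stability gives a fibration
$$\mathrm{Cont}(S^3,\xi_1)\to\mathrm{Diff}_+(S^3)\to\mathcal C_1,$$
and $\mathrm{Diff}_+(S^3)\simeq SO(4)$ by [Ha]. Hence $\pi_0\mathrm{Cont}(S^3,\xi_1)=\pi_1\mathcal C_1/\langle\rho\rangle$, which is infinite dihedral.

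Let $L$ be an oriented non-loose unknot with $\mathrm{tb}=1$, which exists by [EF]. The complement of its standard neighbourhood is a tight solid torus with two longitudinal dividing curves, so it is universally tight. Its contact mapping class group relative to the boundary is trivial [M, Theorem 3.1].

A contactomorphism preserving the oriented Legendrian isotopy class of $L$ can be isotoped to be the identity near $L$ [M, §2.2]. It is therefore contact isotopic to the identity. So the orbit of $L$ is free, and hence infinite.

For $n>1$, a non-loose unknot $L_n$ with invariants $(n,\pm(n-1))$ becomes a non-loose unknot with $\mathrm{tb}=1$ after $n-1$ stabilizations of the appropriate sign [EF, CEMM]. A mapping class preserving the isotopy class of $L_n$ preserves that of its stabilization, so it is trivial. The orbit of $L_n$ is therefore infinite too. ∎
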